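\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\lieg}{{\mathfrak g}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\q}{{\mathbf q}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Families of simple singularities]
{Families of simple singularities and Kac--Wakimoto hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Givental and Milanov proved that the total descendent potential of a simple
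singularity satisfies the principal hierarchy of the same type. We extend
their theorem from the level surfaces of a function to an arbitrary
one-parameter family of $ADE$ surfaces, with any degenerate fibers and any
monodromy at infinity, and we prove the converse. The potential of a family
is a theta series on its Prym variety. It turns tau-functions of the
hierarchies attached to the degenerate fibers into a tau-function of the
hierarchy attached to infinity. All Kac--Wakimoto hierarchies of simply-laced
and twisted types occur, and up to trivial symmetries the construction gives
exactly their quasi-classical solutions. Examples come from compound Du Val
singularities and from the boundary singularities $B_n$, $C_n$, $F_4$.
\end{abstract}

\maketitle

\subsection*{\bf 1. The Kac--Wakimoto hierarchies.}
Every automorphism $\gs$ of a simply-laced root system gives a realization of
a basic representation of an affine Lie algebra by vertex operators
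\cite{KP,Le}. The construction of V.~Kac and M.~Wakimoto \cite{KW} then
produces a hierarchy of Hirota quadratic equations. A.~Givental and T.~Milanov
\cite{GM} showed that the hierarchy of a Coxeter element is satisfied by the
total descendent potential of the corresponding simple singularity. (Their
equations were identified with those of \cite{KW} in \cite{FGM}.)

Our first goal is to obtain the hierarchy of {\em every} $\gs$ from vanishing
cycles. Our second goal is to show that this accounts for {\em all} its
quasi-classical solutions. We begin by writing the hierarchies down.

Let $A$ be a root system of type $A_N$, $D_N$ or $E_N$ with
$\lan\al,\al\ran=2$, let $Q$ be the root lattice and $\hh=Q\otimes\CC$. Let
$\gs$ be an automorphism of $A$ of order $m$, and $\omega=e^{2\pi i/m}$. For
$r\in\frac1m\ZZ$ denote by $\pi_r$ the projection onto the eigenspace $\hh_r$
on which $\gs=e^{-2\pi i r}$. For $\ga,\delta\in Q$ and $\al\in A$ put
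\[ \Pi_{\ga\delta}(\gl,\mu)=\prod_{k=0}^{m-1}
(\gl^{1/m}-\omega^k\mu^{1/m})^{\lan\gs^k\ga,\delta\ran}, \]
\[ C(\ga,\delta)=\prod_{k=0}^{m-1}(-\omega^{-k})^{\lan\gs^k\ga,\delta\ran},
\qquad a_\al=\frac1{m^2}\prod_{k=1}^{m-1}(1-\omega^k)^{\lan\gs^k\al,\al\ran}.\]
Then
\begin{equation}\label{Pi}
\Pi_{\delta\ga}(\mu,\gl)=C(\ga,\delta)\,\Pi_{\ga\delta}(\gl,\mu),\qquad
\lim_{\mu\to\gl}\frac{\Pi_{\al\al}(\gl,\mu)}{(\gl-\mu)^2}
=a_\al\,\gl^{|\pi_0\al|^2-2}.
\end{equation}

We write $\doteq$ for equality up to a non-zero constant factor. There is an
irreducible graded space $T=\bigoplus_{p\in\pi_0Q}T_p$ with operators $e_\ga$
of degree $\pi_0\ga$ such that
\[ e_\ga e_\delta\doteq e_{\ga+\delta},\qquad
e_\ga e_\delta=C(\ga,\delta)\,e_\delta e_\ga,\qquad e_{-\ga}=e_\ga^{-1}.\]
It is unique up to rescaling of the $e_\ga$, and $\dim T_p<\infty$. By Schur's
lemma $e_{\gs\ga}\doteq e_\ga e^{2\pi i\lan\ga,p\ran}$, where $p$ also stands
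for the grading operator.

The times of the hierarchy are the coefficients $t_r\in\hh_r$ of
$t(\gl)=\sum_{r>0}t_r\gl^r$. The {\em Fock space}
$\F=\F_\gs=T\otimes\CC[t]$ is graded by $\deg T_p=|p|^2/2$ and $\deg t_r=r$.
Its completion is denoted $\hat\F$. For $a\in\hh$ let $\p_r(a)$ be the
derivative in $t_r$ along $\pi_ra$, and let $[a,\gl]$ be the shift of the times
by $-\pi_ra\,\gl^{-r}/r$. Define
\begin{gather*}
\lan a,\phi(\gl)\ran=\lan a,t'(\gl)\ran+\lan a,p\ran\gl^{-1}
+\sum_{r>0}\gl^{-r-1}\p_r(a),\\
\Gamma^a(\gl)\Phi(t)=e^{\lan a,t(\gl)\ran}\Phi(t+[a,\gl]),\qquad
X_\al(\gl)=e_\al\,\gl^{\lan\al,p\ran+|\pi_0\al|^2/2-1}\,\Gamma^\al(\gl).
\end{gather*}
Let $\nu$ be the diagram automorphism congruent to $\gs$ modulo the Weyl group.
According to \cite{KP,Le,BK}, the modes of $\phi$ and of the $X_\al$, together
with $1$ and the degree operator, span an affine Lie algebra $\hat\lieg$,
twisted by $\nu$. The space $\F$ is an irreducible integrable highest weight
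module of level one over it.

Put $J=\phi\otimes1-1\otimes\phi$ and
$c_\gs=\frac12\sum_{0<r<1}r(1-r)\dim\hh_r$, and introduce
\begin{equation}\label{H}
H(\gl)=\sum_{\al\in A}a_\al X_\al(\gl)\otimes X_{-\al}(\gl)
-\frac12:\!\lan J(\gl),J(\gl)\ran\!:-\frac{c_\gs}{\gl^2}
=\sum_{k\in\ZZ}H_k\gl^{-k-2}.
\end{equation}
The colons put derivatives on the right. Only integer powers occur, because
$\gl\mapsto e^{2\pi i}\gl$ takes the term of $\al$ to the term of $\gs\al$.
A {\em tau-function of type $\gs$} is a solution $\tau\in\hat\F$ of
\begin{equation}\label{Hirota}
(H_0+c_\nu)\ \tau\otimes\tau=0 .
\end{equation}
We also allow coefficients in $\CC[[\ep]]$. The constant $c_\nu$ is the one
required by \cite{KW}; see Proposition 5. For a Coxeter element $T=\CC$,
$c_\nu=0$ and $c_\gs=N(h+1)/12h$, where $h$ is the Coxeter number. In this
case (\ref{Hirota}) is the equation of \cite{GM}.

Let $\KK=\CC((\gl^{-1}))$, and let $\hh_\KK$ consist of the series
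$\ell=\sum\ell_r\gl^r$ with $\ell_r\in\hh_r$ and $r$ bounded above. Put
$\hat\ell=\Res\lan\ell,\phi\ran d\gl$, where $\Res$ takes the coefficient of
$d\gl/\gl$. This operator is the derivative along a flow of the hierarchy plus
a linear function of $t$ and $p$. It satisfies
\begin{equation}\label{comm}
[\hat\ell,X_\al(\gl)]=\lan\ell(\gl),\al\ran X_\al(\gl).
\end{equation}
Call $\ell$ {\em regular} if $\lan\ell,\al\ran\neq0$ for all roots $\al$.

We say that $\tau=\sum_{k\geq0}\ep^k\tau_k$, $\tau_0\neq0$, is
{\em quasi-classical} if there are a regular $\ell$ and a constant $c$ such that
$\hat\ell-c$ annihilates $\tau_0$, and each $\tau_k$ is annihilated by a power
of $\hat\ell-c$. In other words, the leading term is stationary for one regular
flow, and the corrections are polynomial along it.

For example, let $T=\CC$ and take any {\em asymptotical function}
$\exp\sum\hbar^{g-1}F^{(g)}$ in the sense of \cite{GM}. Put $\ep=\sqrt\hbar$,
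measure the displacement from the center of expansion in units of $\ep$, and
drop the constant terms and the linear term of $F^{(0)}$. Then $\tau_0$ is
Gaussian and each $\tau_k/\tau_0$ has bounded polynomial degree, so the result
is quasi-classical.

By {\em trivial symmetries} we mean products of the following operators:
exponentials of affine functions of $t$; invertible homogeneous operators on
$T$ which commute with the $e_\ga$ up to scalars; and
$\exp\sum_{k>0}\ep^k(\hat\ell_k+c_k)$ with $\ell_k\in\hh_\KK$, $c_k\in\CC$. They
preserve (\ref{Hirota}) and the class of quasi-classical series.

\medskip

\subsection*{\bf 2. The descendent potential of a family.}
Let $f_\rho$ be the miniversal deformation of a simple singularity in three
variables. A curve $\rho(\gl)$ in its base, not contained in the discriminant,
gives surfaces $f_{\rho(\gl)}=0$ whose vanishing cycles form a local system of
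root systems. The paper \cite{GM} deals with the line $\rho-\gl\mathbf 1$.

We call a {\em family} any local system of root systems of type $A$ on
$\CC\setminus U$, where $U=\{u_1,\dots,u_n\}\neq\emptyset$. We require only
that the local monodromy $\gs_i$ around $u_i$ belong to the Weyl group when
$u_i\neq0$. Let $\gs$ be the monodromy along a large circle. All circles are
oriented counterclockwise.

Put $u_0=\infty$, $y_0=\gl$ and $y_i=1/(\gl-u_i)$. Identify the fiber with $A$
along each ray $y_j\gg0$. The monodromy of $y_j\mapsto e^{2\pi i}y_j$ is $\gs$
for $j=0$ and $\gs_j^{-1}$ for $j>0$. The objects of Section 1 formed with this
automorphism and the variable $y_j$ carry the superscript $j$.

For $i>0$ the space $\hat\F^i$ is dual to $\F_{\gs_i}$. Indeed, take for $T^i$
the graded dual space, with reversed degrees and transposed operators. Pair
polynomials with series so that the pairing of $\Phi$ with
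$\exp(-\sum r\lan t_r,s_r\ran)$ is $\Phi(s)$. With $z=\gl-u_i=1/y_i$,
transposition then acts by
\begin{equation}\label{transp}
\phi(z)dz\mapsto\phi^i(y_i)dy_i,\quad X_\al(z)dz\mapsto-X^i_\al(y_i)dy_i,\quad
H(z)dz^2\mapsto H^i(y_i)dy_i^2 .
\end{equation}

The local system becomes trivial on a finite Galois cover $\Sigma$ of $\CC P^1$,
the cameral curve. A {\em form} will mean an equivariant $\hh$-valued
meromorphic $1$-form on $\Sigma$. The invariant part $\mathbb H$ of
$H_1(\Sigma,\mathbb Q)\otimes Q$ is the homology of the Prym variety
\cite{Do}. Fix a Lagrangian subspace $\mathfrak A\subset\mathbb H$. Sum an
invariant fundamental bidifferential of $\Sigma$ over the Galois group and add
products of holomorphic forms. This gives a symmetric kernel $B$ which is a
form in each variable and has zero $\mathfrak A$-periods. Its only
singularities are
\begin{equation}\label{B}
\lan\ga,\delta\ran\frac{d\gl\,d\mu}{(\gl-\mu)^2}\ \text{ on the diagonal},\qquad
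d_yd_{y'}\log\Pi^j_{\ga\delta}(y,y')\ \text{ near }(u_j,u_j).
\end{equation}

For $\bt=(t^0,\dots,t^n)$ and a form $\eta$, put
$(\bt,\eta)=\sum_j\Res\lan t^j(y_j),\eta\ran$, taking the coefficients of
$dy_j/y_j$. The form $\eta_\bt=(\bt,B)$ has the polar parts $dt^j$. The pairing
$V(\bt,\bt')=(\bt,\eta_{\bt'})$ is symmetric. Let $\mathcal L$ be the space of
forms $\xi$ with at most simple poles over the $u_j$ and no other poles. Let
$p^j(\xi)$ be the coefficient of $dy_j/y_j$ in $\xi$.

A {\em chain} $c$ is a finite sum of paths in $\CC\setminus U$ with flat
coefficients in $Q$. A path may begin or end at a point $u_j$ along its ray.
Let $\ga^j(c)$ be the total coefficient with which $c$ arrives at $u_j$, and let
$\p c$ be the rest of the boundary. A {\em cycle} is a chain with $\p c=0$.
Integrals which diverge at $u_j$ are regularized by dropping $\log y_j$ and the
positive powers of $y_j$. Put $\eta_c=\int_cB$ and
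$e_{\ga(c)}=\bigotimes_je^j_{\ga^j(c)}$.

Choose a non-zero function $\theta:\mathcal L\to\bigotimes_jT^j$, with
$\theta(\xi)$ of degree $(p^j(\xi))$, such that for every cycle $b$
\begin{equation}\label{theta}
e^{\int_b\xi}\,\theta(\xi)=\chi(b)\,e_{\ga(b)}\,\theta(\xi+\eta_b)
\end{equation}
with a constant $\chi(b)\neq0$. We ask that $\theta$ be supported on one coset
of the group of all $\eta_b$. By Proposition 2 below such functions exist, and
the {\em theta series}
\begin{equation}\label{Theta}
\Theta(\bt)=\sum_{\xi}\theta(\xi)Z(\bt,\xi),\qquad
Z(\bt,\xi)=\exp\big(\tfrac12V(\bt,\bt)+(\bt,\xi)\big),
\end{equation}
converges. Pairing it with polynomials at $u_1,\dots,u_n$, we get a linear map
\[ \D:\ \F_{\gs_1}\otimes\dots\otimes\F_{\gs_n}\longrightarrow\hat\F_\gs .\]
For the family studied in \cite{GM}, and for inputs depending only on the KdV
times, this is Givental's operator $\hat S^{-1}\Psi\hat R$ (see Section 8).

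Suppose now that the family comes from a threefold with a volume form $\Omega$,
and that each $u_i$ is the value of $\gl$ at a single Morse critical point. Then
$\gs_i$ is the reflection in a vanishing cycle $\beta_i$. The half-integer times
of $\F_{\gs_i}$ are the KdV times. They are related to the arguments $q_k$ of
the Witten--Kontsevich function $\D_{A_1}$ by
$\ep\lan\beta_i,t(z)\ran=\sum q_kI_k(z)$, where $I_k=2(2z)^{k+1/2}/(2k+1)!!$.
Write the integral of $\Omega$ over the Lefschetz thimble as
$-2\pi\sum_{k\geq1}a^i_kI_k(\gl-u_i)$, and put
\[ \Phi_i=\D_{A_1}(\mathbf a^i+\q)/\D_{A_1}(\mathbf a^i)\ \in\
1+\ep\,\CC[t][[\ep]] .\]
We call $\D(\Phi_1\otimes\dots\otimes\Phi_n)$ the {\em total descendent
potential} of the family. At $u_i=0$ we also allow a diagram automorphism as
the monodromy, and then take $\Phi_i=1$.

\medskip

{\bf Theorem 1.} {\em For any family, let $\Phi_i\in\F_{\gs_i}[[\ep]]$ be
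tau-functions of the types $\gs_i$. Then $\D(\Phi_1\otimes\dots\otimes\Phi_n)$
is a tau-function of type $\gs$. In particular, the total descendent potential
satisfies the Kac--Wakimoto hierarchy of the monodromy at infinity.}

\medskip

{\bf Theorem 2.} {\em Let $\gs$ be any automorphism of $A$, and let
$\tau\in\hat\F_\gs[[\ep]]$ have a non-zero leading term. Then $\tau$ is a
quasi-classical tau-function if and only if, up to a trivial symmetry, it is one
of the functions $\D(\Phi_1\otimes\dots\otimes\Phi_n)$ of Theorem 1.}

\medskip

Theorems 1 and 2 of \cite{GM} are the case of our Theorem 1 in which there are
$N$ reflections whose product is a Coxeter element. Certain other conjugacy
classes were reached in \cite{MST} through Fano orbifold lines. In type $A$,
G.~Carlet, J.~van de Leur and S.~Shadrin \cite{CLS} treat Hurwitz spaces of genus
zero. KP integrability for spectral curves of any genus was conjectured by
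G.~Borot and B.~Eynard \cite{BE} (see also \cite{GJZ}) and proved in
\cite{ABDKS}. It deforms the finite-gap solutions of I.~Krichever \cite{Kr}. In
a different direction, Milanov \cite{M2} has extended \cite{GM} to simple
elliptic singularities. We know of no earlier result like Theorem 2.

Several ingredients are borrowed. The summation in (\ref{Theta}) follows
\cite{EM,BE}. The description of Givental's operator by a kernel $B$ comes from
\cite{DOSS,M1}. The normalization of vertex operators by their products is from
\cite{FGM}, and their analytic continuation is studied in \cite{BM}. The link
between stationary solutions and cameral curves is developed in \cite{BF}.

Sections 3 and 4 show that the vertex operators at the different points $u_j$
continue one another. Theorem 1 follows in Section 5. For Theorem 2, the leading
term is treated in Section 6 and the corrections in Section 7. Section 8
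contains examples, and a sharper converse for simple singularities.

\medskip

\subsection*{\bf 3. The phase factors.}
The kernel $B$ has no residues. Hence $\eta_c$ extends across the interior of
$c$ and has simple poles at $\p c$, with residues in $Q$. For chains with
disjoint boundaries the {\em phase factor}
\[ K(c,c')=\exp\int_{c'}\eta_c \]
is therefore well defined and bimultiplicative. Put
$C(c,c')=\prod_jC^j(\ga^j(c),\ga^j(c'))$.

\medskip

{\bf Proposition 1.} {\em The form $\eta_c$ has at most a simple pole over $u_j$,
with the coefficient $-\pi_0\ga^j(c)$ at $dy_j/y_j$. Moreover,}
\[ \int_c\eta_\bt=(\bt,\eta_c),\qquad K(c,c')=C(c,c')\,K(c',c).\]

{\em Proof.} First let $c$ be a {\em tail}, that is, a short path from $u_j$ to
the point $y_j=y$ with a coefficient $\ga$. Thus $\ga^j(c)=-\ga$. Termwise
integration of $\eta=\eta_\bt+\xi$ gives
\begin{equation}\label{tail}
\int_c\eta=\lan\ga,t^j(y)\ran+\lan\ga,p^j(\xi)\ran\log y+([\ga,y],\eta).
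\end{equation}
In the same way, integrating the holomorphic part of $B$ over $c$ amounts to
pairing it with $[\ga,y]$. The singular part (\ref{B}) integrates to
$d_{y'}\log\Pi^j_{\delta\ga}(y',y)$, and for $|y'|>|y|$
\[ \log\Pi^j_{\delta\ga}(y',y)=\lan\pi_0\delta,\ga\ran\log y'
-\sum_{r>0}\frac{\lan\pi_r\delta,\ga\ran}{r}\Big(\frac y{y'}\Big)^r .\]
This gives the pole of $\eta_c$. It also gives
$(\bt,\eta_c)=\lan\ga,t^j(y)\ran+V(\bt,[\ga,y])$, which equals $\int_c\eta_\bt$
by (\ref{tail}). For a second tail $c'$ at $u_j$, with the coefficient $\delta$
and the endpoint $y'$, we find
\begin{equation}\label{Ktail}
K(c,c')=\Pi^j_{\delta\ga}(y',y)\,\exp V([\ga,y],[\delta,y']).
\end{equation}
So the last claim for two such tails is (\ref{Pi}).

A general chain is a sum of tails and compact paths, and we may put the compact
paths in general position. For all remaining pairs of pieces the claims follow by
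changing the order of integration. A crossing of two paths changes the double
integral by $\pm2\pi i\lan\ga,\delta\ran$, which does not affect $K$. $\square$

\medskip

{\bf Proposition 2.} {\em Functions $\theta$ as in (\ref{theta}) exist. For each
of them the components of (\ref{Theta}) converge, also after the terms are
multiplied by the exponential of a linear function of $\xi$, and $\Theta\neq0$.
If a point with trivial monodromy is added to $U$, then $\theta$ can be extended
so that $\D(\Phi\otimes1)=\D(\Phi)$.}

\medskip

{\em Proof.} The operators
$(E_b\theta)(\xi)=e^{-\int_b\xi}e_{\ga(b)}\theta(\xi+\eta_b)$ preserve the
condition on degrees and satisfy $E_bE_{b'}\doteq E_{b+b'}$. They commute, since
by Proposition 1 the factor $K(b',b)/K(b,b')$ cancels the commutator of
$e_{\ga(b)}$ and $e_{\ga(b')}$. We need a common eigenfunction.

Take a holomorphic form $\xi_0$. The functions supported at $\xi_0$ form a
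finite-dimensional space, so the $E_b$ with $\eta_b=0$ have a common
eigenfunction $\theta_0$ there. The group of all $\eta_b$ is finitely generated
and free. Choose cycles $b_1,\dots,b_l$ giving a basis of it. For any
$w\in(\CC^*)^l$ the function
$\sum_{k\in\ZZ^l}w^kE_{b_1}^{k_1}\cdots E_{b_l}^{k_l}\theta_0$ is as required.

The extension to a new point is obtained in the same way. The function
$\theta\otimes1$ is an eigenfunction for the cycles whose coefficient at the new
point is zero, and we sum its translates over the lattice of these coefficients.

Now fix the degrees $p^j$. Two forms contributing to this component differ by an
$\eta_b$ with $\pi_0\ga^j(b)=0$ for all $j$. A multiple of such a $\ga^j(b)$ is
the variation of a lattice vector around $u_j$. So in a multiple of $b$ the ends
can be replaced by small loops without changing the integral of $B$. We are thus
summing over finitely many cosets of the lattice of the $\eta_b$ with compact $b$.

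For compact $b$ the bilinear relations of Riemann apply. The form $\eta_b$ is
holomorphic, its $\mathfrak A$-periods are $2\pi i$ times the intersection numbers
with $b$, and $\operatorname{Re}\int_b\eta_b$ is negative definite on
$(\mathbb H/\mathfrak A)\otimes\mathbb R$. By (\ref{theta}),
\[ |\theta(\xi+\eta_b)|=\exp\Big(\tfrac12\operatorname{Re}\int_b\eta_b
+O(|\eta_b|+1)\Big),\]
and convergence follows. Up to a non-vanishing factor, each component of $\Theta$
is a Fourier series in the linear function $(\bt,\cdot)$ on holomorphic forms.
Every linear function arises from some $\bt$, so $\Theta\neq0$. $\square$

\medskip

\subsection*{\bf 4. The residue sum.}
Let $\Phi\in\bigotimes\F_{\gs_i}$. The superscript $(i)$ marks an operator acting
in the $i$-th factor, in the variable $z=\gl-u_i$. Analytic statements about
vectors of $\hat\F$ are meant coefficient by coefficient.

\medskip

{\bf Proposition 3.} {\em {\rm (a)} The series $\phi(\gl)\D(\Phi)d\gl$ is the
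expansion at infinity of a form without poles over $\CC\setminus U$. Its expansion
at $u_i$ is $\D(\phi^{(i)}(z)\Phi)dz$.

{\rm (b)} The series $X_\al(\gl)\D(\Phi)$ converges for large $\gl$ and continues
analytically along every path in $\CC\setminus U$. Suppose that the path ends on
the ray at $u_j$ and carries $\al$ to $\al'$. Then the result is
$X_{\al'}(\gl)\D(\Phi)$ if $j=0$, and $\D(X^{(j)}_{\al'}(z)\Phi)$ if $j>0$, times a
non-zero constant which depends only on the path and on $\al$.

{\rm (c)} The series $H(\gl)\,\D(\Phi)^{\otimes2}$ is the expansion of a rational
function whose finite poles lie in $U$. Its expansion at $u_i$ is
$\D^{\otimes2}(H^{(i)}(z)\Phi^{\otimes2})$.}

\medskip

{\em Proof.} By (\ref{transp}) it suffices to compare the actions on $\Theta$ of
the operators with superscripts $j=0,\dots,n$. For every $j$ the operator
$\phi^j(y_j)dy_j$ multiplies the term $\theta(\xi)Z(\bt,\xi)$ by the expansion of
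the form $\eta_\bt+\xi$. This proves (a).

For any chain $c$ put
\[ S_c=\sum_\xi\theta(\xi)Z(\bt,\xi)\exp\int_c(\eta_\bt+\xi).\]
If $\p c$ is the point $\gl$ with the coefficient $\al\in A$, put also
\[ \kappa(c)=\lim_{\mu\to\gl}K(c,c_\mu)\frac{d\gl\,d\mu}{(\gl-\mu)^2},\]
where $c_\mu$ is $c$ with its endpoint moved to $\mu$. Both are holomorphic in
$\gl$, and $\kappa$ does not vanish. The definition of $\kappa$ is the same in all
the coordinates $y_j$, since they differ by M\"obius transformations.

Let $c$ be a tail at $u_j$. By (\ref{Pi}) and (\ref{Ktail}),
$\kappa(c)=a^j_\al\,y^{|\pi_0\al|^2-2}e^{V([\al,y],[\al,y])}dy^2$. Expanding
$Z(\bt+[\al,y],\xi)$ and using (\ref{tail}), we get
\begin{equation}\label{local}
X^j_{\pm\al}(y)\Theta\,dy=\big(\kappa(c)/a^j_\al\big)^{1/2}\,
e_{\ga(c)}^{\mp1}\,S_{\pm c}.
\end{equation}

Two chains with the same boundary differ by a cycle $b$. Put
$e_b=\chi(b)e_{\ga(b)}$. By Proposition 1,
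$Z(\bt,\xi)\exp\int_b\eta_\bt=Z(\bt,\xi+\eta_b)$. Shifting the summation index with
the help of (\ref{theta}) gives
\begin{gather*}
S_{c+b}=K(b,c)^{-1}e_bS_c,\qquad
S_{-c-b}=K(b,c)^{-1}K(b,b)^{-1}e_b^{-1}S_{-c},\\
\kappa(c+b)=\kappa(c)\,K(b,b)\,K(b,c)^2\,C(c,b).
\end{gather*}
The second formula is the first one with $-c-b$ in place of $c$, and the third
follows from Proposition 1. Consequently $\kappa(c)^{1/2}e_{\ga(c)}^{-1}S_c$ changes
only by a constant factor when $c$ is replaced by $c+b$. Together with
(\ref{local}) this proves (b).

We claim that
$\mathcal E_\al=\kappa(c)\,e_{\ga(c)}^{-1}S_c\otimes e_{\ga(c)}S_{-c}$ does not change
at all. The scalar factors above contribute $C(c,b)$. We may use $e_be_{\ga(c)}$ in
place of $e_{\ga(c+b)}$, and then the operators contribute
$e_be_{\ga(c)}e_b^{-1}e_{\ga(c)}^{-1}=C(b,c)$. The two factors cancel. Hence
$\sum_\al\mathcal E_\al$ is a single-valued quadratic differential on
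$\CC\setminus U$. By (\ref{local}), its expansion at every $u_j$ is the first sum in
(\ref{H}) applied to $\Theta\otimes\Theta$.

It remains to treat the other two terms of (\ref{H}). Let $\eta',\eta''$ be the forms
$\eta_\bt+\xi$ of the two factors. On a term of $\Theta\otimes\Theta$ the operator
$\frac12:\!\lan J,J\ran\!:dy^2$ acts as $\frac12\lan\eta'-\eta'',\eta'-\eta''\ran$ plus
the trace, on the diagonal, of $B-d_yd_{y'}\log\Pi^j$. On $\hh_r$, $0\leq r<1$, the
kernel $\p_y\p_{y'}\log\Pi^j$ equals
\[ \p_{y'}\frac{(y'/y)^r}{y-y'}=\frac1{(y-y')^2}+\frac{r(1-r)}{2y^2}+O(y-y').\]
So adding the last term of (\ref{H}) turns this trace into the trace of
$B-d\gl\,d\mu/(\gl-\mu)^2$. The result does not depend on $j$. Thus all the series
$H^j(y_j)\Theta^{\otimes2}dy_j^2$ expand one holomorphic quadratic differential on
$\CC\setminus U$. Its poles have finite order, which proves (c). $\square$

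\medskip

Let $L$ be the $\CC[\gl]$-module of equivariant $\hh$-valued meromorphic functions on
$\Sigma$ with poles only over infinity. Expansion at infinity embeds $L$ into $\hh_\KK$.
Expansion of $\ell\in L$ at $u_i$ gives an operator $\hat\ell^{(i)}$, which is
$\lan\ell(u_i),p\ran$ plus a derivative with constant coefficients.

\medskip

{\bf Corollary.} {\em The map $\D$ is injective. For $\ell\in L$ we have
$\hat\ell\,\D(\Phi)=\sum_i\D(\hat\ell^{(i)}\Phi)$. Finally,}
\begin{equation}\label{ressum}
H_0\ \D(\Phi)^{\otimes2}=\sum_{i=1}^n\D^{\otimes2}
\big((H^{(i)}_0+u_iH^{(i)}_{-1})\Phi^{\otimes2}\big).
\end{equation}

Indeed, by (a) and (b) the kernel of $\D$ is a submodule of the irreducible module
$\bigotimes\F_{\gs_i}$, and $\Theta\neq0$. The two identities are the residue theorem,
applied to the form in (a) paired with $\ell$ and to the function in (c) multiplied by
$\gl\,d\gl$.

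\medskip

\subsection*{\bf 5. The KdV-hierarchy and the Casimir operator.}
If $\gs$ is a reflection or a diagram automorphism, then $T_0$ is one-dimensional. We
denote a basis vector by $1$. For the reflection in $\beta$ put $\zeta=\sqrt\gl$ and
\[ Y(\zeta)=\Gamma^{\beta/2}(\gl)\otimes\Gamma^{-\beta/2}(\gl),\qquad
\psi(\gl)=\big(Y(\zeta)-Y(-\zeta)\big)/\zeta .\]
A function $\Phi$ of the half-integer times is a {\em KdV tau-function} if
$\psi(\gl)\Phi^{\otimes2}$ has no negative powers of $\gl$. The modes of $\Gamma^\beta$
are infinitesimal symmetries of this condition \cite[Ch.~14]{K}. By Kontsevich's theorem
\cite{Ko}, $\D_{A_1}$ satisfies it; see \cite[Section 4]{GM}.

\medskip

{\bf Proposition 4.} {\em {\rm (a)} If $\gs$ is a reflection and $\Phi\in\F[[\ep]]$ is a
KdV tau-function, then $H(\gl)\Phi^{\otimes2}$ has no negative powers of $\gl$.

{\rm (b)} If $\gs$ is a diagram automorphism, then $(H_0+c_\gs)\,1\otimes1=0$.}

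\medskip

{\em Proof.} (a) We group the roots as in \cite[Section 6]{GM}. Since $\Phi$ does not
depend on the integer times and has $p=0$, the roots orthogonal to $\beta$ and the
components of $J$ orthogonal to $\beta$ give no pole. If $\lan\al,\beta\ran=1$, then
$|\pi_0\al|^2=3/2$, and the term of $\al$ is $\zeta^{-1}Y(\zeta)\Phi^{\otimes2}$ times a
power series in $\gl$. The term of $\gs\al$ is obtained by $\zeta\mapsto-\zeta$. Their
sum is therefore a power series times $\psi(\gl)\Phi^{\otimes2}$.

What remains is the operator (\ref{H}) of the root system $\{\pm\beta\}$, which we denote
$H^{A_1}$. With $\mu=\zeta'^2$, normal ordering gives
\[ (\gl-\mu)\psi(\gl)\psi(\mu)=\sum_\pm
\frac{(\zeta-\zeta')^2:\!Y(\pm\zeta)Y(\pm\zeta')\!:
-\,(\zeta+\zeta')^2:\!Y(\pm\zeta)Y(\mp\zeta')\!:}{\zeta\zeta'} .\]
The right side is symmetric in $\gl$ and $\mu$. Applied to $\Phi^{\otimes2}$ it has no pole
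in $\mu$, hence none in $\gl$. Its Taylor series at $\mu=\gl$ is
$-8+4(\gl-\mu)^2H^{A_1}(\gl)+\dots$, and the claim follows.

(b) A diagram automorphism fixes the sum of the positive roots, so $\pi_0\al\neq0$ for all
$\al$. Hence the first two terms of (\ref{H}), applied to $1\otimes1$, contain only powers
of $\gl$ greater than $-2$. $\square$

\medskip

Let $v\in\F$ be a homogeneous highest weight vector, of weight $\Lambda$. The submodule of
$\F\otimes\F$ generated by $v\otimes v$ is called the {\em Cartan component}. We use the
following standard facts.
\begin{enumerate}
\item The field $H(\gl)$ is a multiple of the coset Virasoro field of \cite{GKO}. It
commutes with the diagonal action of the modes of $\phi$ and $X_\al$. Up to an additive
constant, $H_0$ is the Casimir operator $\sum x_k\otimes x^k$ formed with dual bases of
$\hat\lieg$. (The coefficients $a_\al$ are the right ones because
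$a_\al X_\al(\gl)X_{-\al}(\mu)\sim(\gl-\mu)^{-2}$ by (\ref{Pi}).)
\item The eigenspace of the Casimir operator containing $v\otimes v$ is the Cartan
component. A vector $w\otimes w$ belongs to it if and only if $w$ is proportional to a vector
in the orbit of $v$ under the Kac--Moody group \cite{PK}, \cite[Ch.~14]{K}.
\end{enumerate}

\medskip

{\bf Proposition 5.} {\em The kernel of $H_0+c_\nu$ on $\F\otimes\F$ is the Cartan
component. If $\nu=1$, then $H_{-1}$ vanishes on it.}

\medskip

{\em Proof.} Write $\gs$ as a product of $\nu$ and reflections. Take a family with these
local monodromies, placing $\nu$ at the origin. By Proposition 4 and (\ref{ressum}),
$\D(1\otimes\dots\otimes1)$ is a non-zero solution of (\ref{Hirota}). So is its homogeneous
component $w$ of lowest degree. The orbit of $w$ spans $\F$, so some translate of $w$ has a
non-zero component along $v$. Since $H_0$ preserves weights, it follows that
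$(H_0+c_\nu)\,v\otimes v=0$. Now apply (2).

Let $\nu=1$, and let $\delta$ be the basic imaginary root. By (1), $H_{-1}(v\otimes v)$ is a
symmetric singular vector of weight $2\Lambda-\delta$. Exactly one simple root is not
orthogonal to $\Lambda$. It occurs once in $\delta$, and it occurs in $\Lambda-\Lambda'$ for
every other weight $\Lambda'$ of $\F$. Our vector is therefore $v\otimes w+w\otimes v$ with $w$
singular of weight $\Lambda-\delta$, and so $w=0$. $\square$

\medskip

(The vanishing of further modes of $H$ was observed by B.~Bakalov; see \cite{M2}.)

\medskip

{\em Proof of Theorem 1.} Apply (\ref{ressum}). If $u_i\neq0$, then $\gs_i$ lies in the Weyl
group, and the $i$-th term vanishes by Proposition 5. The monodromy at the origin has the same
diagram automorphism as $\gs$, so the origin contributes $-c_\nu\D(\Phi)^{\otimes2}$. This is
(\ref{Hirota}). By Proposition 4 the inputs of the total descendent potential are
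tau-functions. $\square$

\medskip

\subsection*{\bf 6. Stationary solutions.}
Modulo scalars, the modes of $\phi$ and $X_\al$ span a loop algebra over $\CC[\gl^{\pm1}]$.
Extend the scalars to $\FF=\CC(\gl)$ and to $\KK$, and denote the resulting simple Lie algebras
by $\lieg_\FF\subset\lieg_\KK$. An element $x\in\lieg_\KK$ acts on $\hat\F$ by an operator
\[ \hat x=\hat\ell+\Res\sum_{\al}x_\al(\gl)X_\al(\gl)\,d\gl,\qquad\ell\in\hh_\KK,\]
where the terms of the sum are permuted by the monodromy. The subspace $\hh_\KK$ is a Cartan
subalgebra.

Let $G$ be the simply connected group over $\FF$ with the Lie algebra $\lieg_\FF$. Integrable
representations of a loop algebra exponentiate to projective representations of the loop group
(see \cite{HK} for the twisted case). So $G(\CC((\gl)))$ acts projectively on $\F$ and, dually,
$G(\KK)$ acts projectively on $\hat\F$. These actions are compatible with the adjoint action and
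preserve tau-functions.

The stabilizer $\mathfrak p\subset\lieg_\KK$ of the line $\CC v$ is a $\CC[\gl]$-lattice in
$\lieg_\FF$. No other line in $\hat\F$ is stable under $\mathfrak p$, since a vector spanning such a
line is singular.

\medskip

{\bf Proposition 6.} {\em Every non-zero tau-function $\tau\in\hat\F$ is proportional to $gv$ for
some $g\in G(\KK)$. If $w\in\hat\F$ solves the linearized equation
$(H_0+c_\nu)(w\otimes\tau+\tau\otimes w)=0$, then $w=(\hat x+c)\tau$ with $x\in\lieg_\KK$ and
$c\in\CC$.}

\medskip

{\em Proof.} We start with the second claim for $\tau=v$. We may assume that $w$ has a weight
$\Lambda-\mu$ with $\mu\neq0$. The equation says that $w\otimes v+v\otimes w$ is an eigenvector of
the Casimir operator with the eigenvalue $(\Lambda|\Lambda)$. Taking the component along $v$ in the
second factor, we get $(\Lambda|\mu)\,w\in\hat\lieg v$. Since $(\Lambda|\mu)>0$, the claim follows.
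It then holds at every point of the orbit of $v$.

The lowest component $w_0$ of $\tau$ is a tau-function, so it lies in the orbit by fact (2).
Suppose that $g\in G(\KK)$ acts as $1$ plus terms raising the degree, and that $\tau\neq gw_0$. The
lowest component of $\tau-gw_0$ solves the linearized equation at $w_0$. Hence it equals
$\hat xw_0$, where $\hat x$ is homogeneous and raises the degree. Replace $g$ by $e^xg$ and repeat.
The process converges in $G(\KK)$. $\square$

\medskip

For a given family, the pairs $(\gl,\al)$ form a finite covering of $\CC\setminus U$, possibly
disconnected. Extend it to a smooth affine curve $\Sigma_A$, finite over $\CC$, and let $\cO$ be
its ring of regular functions. Each $\ell\in L$ defines a function $\lan\ell,\al\ran\in\cO$. Put
$\Delta=\prod_i(\gl-u_i)$.

Let $\varphi$ be a linear function on $\hat\F$ which depends on finitely many homogeneous
components. We call the collection $s=(s_\al)$, $s_\al=\varphi(X_\al(\gl)\D(\Phi))$, a
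{\em matrix coefficient} of $\Phi$. By Proposition 3(b) and injectivity of $\D$, every
$\Phi\neq0$ has a matrix coefficient $s^0$ with all $s^0_\al\neq0$. By the same proposition, the
ratio $s/s^0$ is a rational function on $\Sigma_A$ for every matrix coefficient $s$ of every input.

\medskip

{\bf Proposition 7.} {\em Let a non-zero tau-function $\tau\in\hat\F$ be an eigenvector of
$\hat\ell$, where $\ell\in\hh_\KK$ is regular. Then there are a family with $\ell\in L$ and
tau-functions $\Phi_i\in\F_{\gs_i}$ such that $\tau=\D(\bigotimes\Phi_i)$ up to a trivial symmetry.}

\medskip

{\em Proof.} Write $\tau\doteq gv$. Then $g^{-1}\ell\in\mathfrak p$ is a regular semisimple element
of $\lieg_\FF$. The roots of its centralizer form a local system outside a finite set $U\ni0$. The
monodromy around $u\neq0$ lies in the Weyl group, because $\lieg_\FF$ splits over $\CC((\gl-u))$.
Near infinity, $g$ identifies the local system with $(A,\gs)$. The eigenvalues of
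$\operatorname{ad}(g^{-1}\ell)$ on the lattice $\mathfrak p$ are integral over $\CC[\gl]$, so
$\ell\in L$.

Choose a theta series for this family and any non-zero tau-functions $\Phi_i'\in\F_{\gs_i}$. By
Theorem 1 and Proposition 6, $\tau'=\D(\bigotimes\Phi'_i)\doteq g'v$ with $g'\in G(\KK)$. By the
Corollary, $\Delta^k\ell$ annihilates $\tau'$ for large $k$. Hence $g'^{-1}\ell\in\lieg_\FF$.

The elements of $G$ taking $g^{-1}\ell$ to $g'^{-1}\ell$ form a torsor under a torus over $\FF$. By
Tsen's theorem such a torsor has a rational point \cite{Se}, say $g''\in G(\FF)$. The element
$g(g'g'')^{-1}$ centralizes $\hh_\KK$. It multiplies each $X_\al(\gl)$ by a scalar series and adds
to $\phi(\gl)$ a scalar series of order $O(\gl^{-1})$. It is therefore the exponential of a linear
function times an operator on $T$, and it is a trivial symmetry. So we may assume that
\[ \tau\doteq\tilde g\,\tau',\qquad\tilde g=g'g''g'^{-1}.\]
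Here $\tilde g$ is an $\FF$-point of the group whose Lie algebra is $g'\lieg_\FF$. We will move it
through $\D$.

Fix a matrix coefficient $s^0$ of $\bigotimes\Phi'_i$ as above. Let $\mathfrak a\subset\lieg_\KK$
consist of the elements whose Cartan part lies in $L\otimes\FF$ and for which $x_\al s^0_\al$ is a
rational function on $\Sigma_A$. This is an $\FF$-space of dimension $N+|A|$. By Proposition 3 an
element $x\in\mathfrak a$ has an expansion $x^{(i)}$ in the loop algebra at each $u_i$. If $x$ has no
poles over $\CC\setminus U$, the residue theorem gives
\begin{equation}\label{Ward}
\hat x\,\D(\Phi)=\sum_i\D(\hat x^{(i)}\Phi)\qquad\text{for all }\Phi .
\end{equation}
After multiplication by a suitable polynomial, any $x\in\mathfrak a$ thus annihilates $\tau'$. Hence
$\mathfrak a\subset g'\lieg_\FF$, and equality holds by the dimension count.

Add points to $U$, with the inputs $1$, until the lattices $\mathfrak p'=g'\mathfrak p$ and
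$\tilde g\mathfrak p'$ have no poles outside $U$. By Proposition 2 this changes neither $\tau'$ nor
$\mathfrak a$. Formula (\ref{Ward}) and injectivity of $\D$ now have two consequences. First,
$\mathfrak p'$ stabilizes each line $\CC\Phi'_i$. Second, $x\mapsto x^{(i)}$ preserves brackets on
$\mathfrak p'$, and hence on $\mathfrak a$.

The algebras being simple and of equal dimension, this map identifies
$\mathfrak a\otimes_\FF\CC((z))$ with the loop algebra at $u_i$. So $\tilde g$ acts projectively on
$\F_{\gs_i}$, and $\Phi_i=\tilde g\Phi'_i$ is a tau-function. By (\ref{Ward}) the line of
$\D(\bigotimes\Phi_i)$ is stable under $\tilde g\mathfrak p'$. The only such line is that of
$\tilde g\tau'$. $\square$

\medskip

\subsection*{\bf 7. Deformations of stationary solutions.}
The next proposition shows that a polynomial deformation of a stationary solution is concentrated
at finitely many points of $\Sigma_A$.

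\medskip

{\bf Proposition 8.} {\em Let $\tau_0=\D(\Phi)\neq0$, and let $x\in\lieg_\KK$ have zero Cartan part.
In each of the following cases $\hat x\tau_0=\sum_i\D(x_i\Phi)$, where $x_i$ is a finite linear
combination of modes of the indicated operators $X^{(i)}_\al$.

{\rm (a)} For some $\ell\in L$, the polynomial $\prod_\al\lan\ell,\al\ran$ has all its zeros in $U$,
and $(\hat\ell-c)\tau_0=(\hat\ell-c)^k\hat x\tau_0=0$. Then only the roots with
$\lan\ell(u_i),\al\ran=0$ occur.

{\rm (b)} Each $\gs_i$ is the reflection in a root $\beta_i$, $\Phi=1$, and $\hat x\tau_0$ is
annihilated by all products of $k$ operators $\hat\ell$ with $\ell\in L$. Then only $\al=\pm\beta_i$
occur.}

\medskip

{\em Proof.} Let $\cS$ be the space of matrix coefficients of $\Phi$. Regard $x$ as the linear
function $s\mapsto\Res\sum x_\al s_\al d\gl$ on $\cO\cS$. On the matrix coefficient defined by
$\varphi$ it takes the value $\varphi(\hat x\tau_0)$.

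The elements of $\cS$ are holomorphic over $\CC\setminus U$. Their orders over $U$ are bounded below,
since each $X^{(i)}_\al(z)\Phi$ has finitely many negative powers. So $\cO\cS/s^0$ is an invertible
fractional ideal of $\cO$.

Suppose that $x$ vanishes on $\mathcal J\cS$, where $\mathcal J\subset\cO$ is an ideal whose zeros lie
over $U$. An element of $\cS$ belongs to $\mathcal J\cS$ as soon as finitely many coefficients of its
expansions at these zeros vanish. Hence, on $\cS$, the function $x$ is a linear combination of these
coefficients. By Proposition 3(b) they have the form $\varphi(\D(x_i\Phi))$, where $x_i$ is a mode of
$X^{(i)}_\al$ and $(u_i,\al)$ is a zero of $\mathcal J$. It remains to find $\mathcal J$.

Note that by (\ref{comm}), if $(\hat\ell-c)\tau_0=0$, then replacing $\varphi$ by
$\varphi\circ(\hat\ell-c)$ multiplies $s$ by $\lan\ell,\al\ran$.

(a) For large $l$ the module $\Delta^lL$ annihilates $\tau_0$. Let $I\subset\cO$ be the algebra without
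unit generated by the functions $\lan\ell',\al\ran$ with $\ell'\in\Delta^lL$. It is a $\CC[\gl]$-module,
and $I\cS\subset\cS$. Over a point outside $U$ the fiber of $\Sigma_A$ is the finite set
$A\subset\hh\setminus0$, and linear functions generate all functions on it. By Nakayama's lemma
$I\supset\Delta^{l'}\cO$ for some $l'$. By hypothesis $x$ vanishes on $\lan\ell,\al\ran^k\cS$, so we may
take $\mathcal J=\lan\ell,\al\ran^k\Delta^{l'}\cO$.

By the Corollary, a mode of $X_\al^{(i)}$ shifts the generalized eigenvalue of $\hat\ell$ by
$\lan\ell(u_i),\al\ran$. Projection onto the generalized eigenspace of $c$ removes the unwanted roots.

(b) Now all of $L$ annihilates $\tau_0$. Define $I$ as before with $l=0$. Then $x$ vanishes on $I^k\cS$.
Near $u_i$ the module $L$ is generated by the constant vectors $a\perp\beta_i$ and by $z^{1/2}\beta_i$.

The points of $\Sigma_A$ over $u_i$ are the orbits of $\gs_i$. Two roots differing by a multiple of
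$\beta_i$ lie in one orbit, so the functions $\lan a,\al\ran$ separate these points. At each ramification
point $z^{1/2}\lan\beta_i,\al\ran$ is a local coordinate. Thus $\CC[\gl]+I$ maps onto every fiber of $\cO$,
and so equals $\cO$. It follows that $I$ is an ideal. Its only zeros are the points $(u_i,\pm\beta_i)$, and
we take $\mathcal J=I^k$. $\square$

\medskip

{\em Proof of Theorem 2.} The functions of Theorem 1 are quasi-classical. Indeed, by the Corollary we can
take $c=0$ and any regular $\ell\in\Delta^lL$ with $l$ large.

Conversely, let $\tau$ be a quasi-classical tau-function. By Proposition 7 we may assume that $\ell\in L$
and $\tau_0=\D(\bigotimes\Phi_i^0)$. Add the zeros of $\prod\lan\ell,\al\ran$ to $U$. Let
$\mathcal N\subset\hat\F$ consist of the vectors annihilated by some power of $\hat\ell-c$. This space is
stable under all $\hat\ell'$ with $\ell'\in\hh_\KK$, because $[\hat\ell,\hat\ell']$ is a scalar.

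Suppose by induction on $k\geq1$ that
\[ \tau\equiv\tilde\tau=e^{P}\,\D\big(\textstyle\bigotimes\Phi_i\big)\mod\ep^k,\qquad
P=\displaystyle\sum_{0<l<k}\ep^l(\hat\ell_l+c_l).\]
Suppose also that $\Phi_i$ is obtained from $\Phi^0_i$ by operators $\exp(\ep^lx_i)$, with $x_i$ as in
Proposition 8(a). Then the $\Phi_i$ are tau-functions. By Theorem 1 so is $\tilde\tau$, and its coefficients
lie in $\mathcal N$.

The coefficient $w$ of $\ep^k$ in $\tau-\tilde\tau$ therefore lies in $\mathcal N$ and solves the linearized
equation at $\tau_0$. By Proposition 6, $w=(\hat\ell_k+c_k+\hat x)\tau_0$, where $x$ has zero Cartan part.
Hence $\hat x\tau_0\in\mathcal N$, and Proposition 8(a) provides operators $x_i$. Replacing $P$ by
$P+\ep^k(\hat\ell_k+c_k)$ and $\Phi_i$ by $\exp(\ep^kx_i)\Phi_i$ gives the congruence modulo $\ep^{k+1}$. The
process converges $\ep$-adically. $\square$

\medskip

\subsection*{\bf 8. Examples.} $\ $

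\medskip

{\em Simple singularities.} Consider the family $f_\rho=\gl$, where $f_\rho$ has $N$ distinct critical
values. Here $\gs$ is a Coxeter element. By the Euler characteristic,
\[ \dim\mathbb H=\operatorname{rk}(\gs-1)+\sum_i\operatorname{rk}(\gs_i-1)-2N=0,\]
so there are no holomorphic forms. We use the notation of \cite{GM}, with $\rho$ for the deformation
parameter, and measure the variables $\q$ in units of $\ep$. Let $\D'=\hat S_\rho^{-1}\Psi\hat R_\rho$.

We claim that $\D\doteq\D'$ on polynomials in the KdV times. Differentiate Theorems A and C of \cite{GM} with
respect to the cycle, at zero. This shows that $\phi(\gl)\D'(\Phi)$ is made of the periods
$I^{(k)}(\gl,\rho)$, and that its $\beta_i$-component expands at $u_i$ as that of $\D'(\phi^{(i)}(z)\Phi)$. The
components orthogonal to $\beta_i$ are holomorphic at $u_i$. By Proposition 3(a) the map $\D$ has the same
local properties.

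Choose $c$ so that $D=\D-c\D'$ sends $1$ to a series without constant term. Let $D_k$ be the part of $D$ in
which the polynomial degrees of the input and of the output add up to $k$. In total degree $k$, the polar parts
of the form $\phi(\gl)D(\Phi)d\gl$ are given by $D_{k-1}$, and its regular parts determine $D_{k+1}$. Since
there are no holomorphic forms and $D_{-1}=D_0=0$, we get $D=0$.

Now expand the tame KdV tau-functions of \cite[Theorem 2]{GM} about their centers, after the string flow has
been applied. Up to constant factors they lie in $1+\ep\CC[t][[\ep]]$. Hence that theorem, and with it the main
theorem of \cite{GM}, is contained in Theorem 1.

In this case the converse takes a sharper form. Let $V_\rho$ be the quadratic form defined by
$\hat S_\rho^{-1}1=e^{V_\rho/2}$.

\medskip

{\bf Theorem 3.} {\em Let an asymptotical function $\exp\sum\hbar^{g-1}F^{(g)}$ satisfy the Hirota equation of
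\cite{GM}. Then the quadratic differential of $F^{(0)}$ at the center of expansion is $V_\rho$ for a unique
$\rho$. If $f_\rho$ has $N$ distinct critical values, then, up to the exponential of an affine function, the
expansion equals
\[ \hat S_\rho^{-1}\,\Psi\,\hat R_\rho\,(\Phi_1\otimes\dots\otimes\Phi_N) \]
with KdV tau-functions $\Phi_i\in1+\ep\,\CC[t][[\ep]]$.}

\medskip

The first statement classifies the Gaussian solutions, the subject of \cite[Section 9(b)]{GM}. For the types
$A$ and $D$ it is due to Givental \cite{Gi} and to J.~Cheng and Milanov \cite{CM}.

\medskip

{\em Proof.} The leading term in $\ep$ is a Gaussian solution $e^{V/2}$. By \cite[Section 9(c)]{GM}, every
$e^{V_\rho/2}$ is a solution. The formula given there shows that the numbers $V_\rho(\mathbf 1,\q_0)$ are the flat
coordinates of $\rho$. It also shows that the derivatives of $V_\rho$ at $\rho=0$ are the $N$ forms
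$(\q_0\bullet\q_0,\p_a)$.

Take the unique $\rho$ with $V_\rho(\mathbf 1,\q_0)=V(\mathbf 1,\q_0)$ for all $\q_0$. Suppose that $V\neq V_\rho$. The
lowest homogeneous component $w$ of $V-V_\rho$ solves the linearized equation at $1$. So $w\in\hat\lieg\cdot1$ by
Proposition 6.

Let $\mathcal Y$ be the quotient of $\hat\lieg\cdot1$ by the affine functions. It is spanned by the coefficients of
$e^{\lan\al,t(\gl)\ran}$, with one root $\al$ from each of the $N$ orbits of $\gs$. Its homogeneous components thus
have dimension at most $N$. A vector $a$ spanning $\hh_{1/h}$ is orthogonal to no root, and $\p_{1/h}(a)$ multiplies
$e^{\lan\al,t(\gl)\ran}$ by $\lan\al,a\ran\gl^{1/h}$. So this derivative maps each component of $\mathcal Y$ onto the
preceding one, and its kernel has total dimension at most $N$.

The quadratic forms in $\hat\lieg\cdot1$ embed into this kernel. They are therefore spanned by the $N$ forms
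$(\q_0\bullet\q_0,\p_a)$. Since $w(\mathbf 1,\q_0)=0$, we get $w=0$, a contradiction.

Now let the critical values be distinct, so that $\tau_0\doteq\D(1)$. Each $\tau_k/\tau_0$ has bounded polynomial
degree, and every $\hat\ell$ with $\ell\in L$ lowers this degree. We can repeat the induction of Section 7 with
Proposition 8(b) in place of 8(a). Only modes of $\Gamma^{\beta_i}$ are used, so the $\Phi_i$ are KdV tau-functions.

Since there are no holomorphic forms, every polar part at infinity is that of an element of $L$. So each $\hat\ell_k$
is a linear function plus an operator from $L$. By the Corollary, the latter only translates the $\Phi_i$. $\square$

\medskip

{\em Compound Du Val singularities.} An isolated threefold singularity with a simple hyperplane section $\gl=0$ has an
equation $f_{\rho(\gl)}=0$. After a small perturbation, the curve $\rho(\gl)$ meets the discriminant transversally. The
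local system on the disc extends to $\CC$, and any volume form defines a total descendent potential. By Theorem 1 it
satisfies the hierarchy of the monodromy of the unperturbed family, whatever its conjugacy class and whatever the
dimension of the Prym variety. The setting of \cite{GM} is that of a smooth threefold.

\medskip

{\em Boundary singularities.} In \cite[Section 9(e)]{GM} the authors ask for Hirota equations attached to the boundary
singularities, and for a source of the twisted hierarchies in singularity theory. Let $f_\rho(y,x_1)$ be the miniversal
deformation of
\[ B_n:\ y^n+x_1^2,\qquad C_n:\ yx_1+x_1^n,\qquad F_4:\ y^2+x_1^3,\]
with the boundary $y=0$. The surfaces
\[ f_\rho(x_0^2,x_1)+x_2^2=w\,x_0 \]
deform the simple singularities $A_{2n-1}$, $D_{n+1}$ and $E_6$ respectively. Dividing by the involution which changes
the signs of $w$, $x_0$ and $x_2$, we get a family over the line $\gl=w^2$.

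Assume that the surface over $w=0$ is smooth. The involution preserves its holomorphic $2$-form, and so fixes the period
vector, which lies on no mirror. Hence the monodromy at $\gl=0$ is a diagram automorphism. It is not the identity,
because $x_0$ times the $2$-form is anti-invariant.

The monodromy $\gs$ at infinity can be computed at $\rho=0$, where the family is weighted-homogeneous. If the period vector
has weight $1$, then $\gl$ has weight $4n-2$, $2n+2$ or $18$. So the period vector is a regular eigenvector of $\gs$, with
an eigenvalue of this order. These orders are the twisted Coxeter numbers, and $\gs$ is a twisted Coxeter element by
\cite{Sp}. Theorem 1 thus attaches to $B_n$, $C_n$ and $F_4$ the principal hierarchies of
\[ A^{(2)}_{2n-1},\qquad D^{(2)}_{n+1},\qquad E^{(2)}_6 .\]

\medskip

\subsection*{\bf 9. Open questions.} $\ $

(a) Our total spaces and degenerations are arbitrary, but the root system of the fiber is finite. We do not answer the
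question of \cite[Section 9(g)]{GM} on functions with arbitrary isolated singularities. The first case to try for a common
generalization of Theorem 1 and \cite{M2} is that of families of simple elliptic surfaces.

(b) The untwisted algebras of types $B$, $C$, $F$, $G$ are not covered, since their basic representations are not of the
form $T\otimes\CC[t]$ used here. Also, the potentials we attach to boundary singularities belong to the function $\gl=w^2$.
We make no claim about the potentials of the Frobenius manifolds $B_n$, $C_n$, $F_4$.

(c) The series in $\ep$ are formal. We do not know in general whether they are asymptotic expansions of analytic solutions.

\end{document}
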